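# The Witten equation with white noise and the N=2 Wess–Zumino model at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the scalar field of the two-dimensional $N=2$ Wess–Zumino model in infinite volume, for every polynomial superpotential $W$. Its law is a probability measure whose pure phases satisfy all the Osterwalder–Schrader axioms. In each pure phase the vacuum expectation $\kappa$ is a critical point of $W$, and the mass gap is at most $|W''(\kappa)|$. In particular, the Landau–Ginzburg models $W=\lambda u^n$ exist and are massless. The proof applies the a priori estimates of Fan, Jarvis and Ruan to the Witten equation driven by white noise.

## 1. Introduction

Let $W$ be a complex polynomial of degree $n\ge3$. The $N=2$ Wess–Zumino model couples a complex scalar $u$ to a Dirac fermion. Integrating out the fermion gives the formal measure
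$$\det\big(\mathcal D+W''(u)P_++\overline{W''(u)}P_-\big)\,\exp\Big(-\tfrac12\int(|\nabla u|^2+|W'(u)|^2)\Big)\prod_x du(x),\tag{1}$$
where $\mathcal D$ is the skew-adjoint Dirac operator and $P_\pm$ are the chiral projections. The problem is to construct (1) on $\mathbb R^2$.

**Previous results.** Jaffe, Lesniewski and Weitsman [JLW, JL] constructed the model in finite spatial volume. Janowsky and Weitsman [JW] constructed the infinite-volume theory by a cluster expansion, in a restricted parameter region where there are several massive phases. To my knowledge, no infinite-volume construction was known outside such a region.

This leaves out the critical models $W=\lambda u^n$, which are conjectured to flow to the $N=2$ superconformal minimal models [KMS, VW]. There is numerical evidence for that conjecture [KK]. On a lattice torus the determinant in (1) takes both signs [KK].

**Result.** Identify $\mathbb R^2=\mathbb C$ and put $D=\partial_1+i\partial_2$. *White noise* means the centered complex Gaussian field with $E\,\xi(f)^2=0$ and $E|\xi(f)|^2=2\|f\|_2^2$. Section 4 defines the measure (1) on the sphere of radius $R$, without counterterms. Call it $\mu_R$.

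**Theorem.** *Let $W$ be any complex polynomial of degree $n\ge3$.*

**(a)** *For large $R$, $\mu_R$ is a probability measure. Every sequence $R\to\infty$ has a subsequence along which the stereographic images of $\mu_R$ converge weakly on $H^{-1}_{\rm loc}(\mathbb C)$. Let $\mu$ be any such limit.*

**(b)** *The measure $\mu$ is Euclidean invariant and reflection positive. For some Schwartz norm, $\|u(f)\|_{L^q(\mu)}\le Cq^{2/3}\|f\|$ for all $q\ge2$. Almost every ergodic component of $\mu$ (a "pure phase") has the same properties and clusters. By [OS], it defines a Wightman theory with a unique vacuum.*

**(c)** *Under $\mu$ and in each pure phase, $W'(u)$ exists as the limit of $W'$ applied to the mollified field. For every $|\zeta|=1$,*
$$\xi_\zeta:=Du+\zeta\,\overline{W'(u)}\quad\text{is white noise.}\tag{2}$$
*The field $u$ is not Gaussian.*

**(d)** *In each pure phase, the vacuum expectation $\kappa=Eu$ and the mass gap $m\ge0$ satisfy*
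$$W'(\kappa)=0,\qquad m\le|W''(\kappa)|.$$

**Corollary.** *Let $\lambda\ne0$. If $W=\lambda u^n$, no pure phase has a mass gap. If $W'=\lambda(u^{n-1}-1)$, there are at least $n-1$ distinct pure phases, whatever the value of $\lambda$.*

The identities (2) are the supersymmetric Ward identities in Nicolai's form. The fermions enter only through their determinant, and I do not construct correlation functions with fermionic insertions. I also do not claim uniqueness of $\mu$ or identify the infrared conformal field theory.

**Method.** The left side of (2) is the Witten operator. The key idea of Fan, Jarvis and Ruan [FJR] is that its solutions satisfy $D(W(u))=-\zeta|W'(u)|^2$. This gives an interior bound independent of boundary data, and a vanishing theorem at marked points (the Witten Lemma). These make the solution space compact, so that it can be counted.

We carry out this count on the sphere with one marked point and white-noise forcing. The count is one. It follows that under $\mu_R$ the Witten operator applied to $u$ has entropy $o(R^2)$ relative to white noise. The interior bound then gives the infinite-volume limit.

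Several other ideas are borrowed. The formal link between (1) and (2) is due to Nicolai, Parisi–Sourlas and Cecotti–Girardello [Ni, PS, CG]. Duch, Dybalski and Jahandideh [DDJ] used growing spheres to obtain Euclidean invariance for $P(\phi)_2$. We also use Nelson's stability argument (see [GJ]), renormalized determinants as in Seiler [Se], the Da Prato–Debussche decomposition [DPD], and Bers' generating pairs [Be].

## 2. Notation and standard facts

Put $d=n-1$ and $\tau=1/(100n^2)$. The letters $C,N$ denote large constants and $\gamma$ a small positive one. They may change from line to line, and they do not depend on $R\ge1$ unless $R$ has been fixed.

**Function spaces.** We write $\|\cdot\|_s$ for the norm of $\mathcal C^s=B^s_{\infty,\infty}$, and $S_p$ for the Schatten classes. Multiplication is continuous
$$\mathcal C^{-t}\times\mathcal C^s\to\mathcal C^{-t}\quad(s>t>0),\qquad \mathcal C^{-\tau}\times W^{2\tau,q}\to W^{-2\tau,q}.$$
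A dyadic partition of unity around $0$ shows that $z/\bar z$ is a multiplier of $\mathcal C^{-\tau}$. It also shows that elements of $\mathcal C^{-\tau}$ can be integrated against $1/z$ near $0$.

**The sphere.** We work on the unit sphere $S^2=\mathbb C\cup\{\infty\}$ and account for the radius by replacing $W$ with $RW$. Put $\sigma=2/(1+|z|^2)$, so that $dA=\sigma^2d^2z$. Integrals over $S^2$ use $dA$. The chordal distance is $r(x,y)=\sqrt{\sigma(x)\sigma(y)}\,|x-y|$, and a cap of chordal radius $r$ has area $\pi r^2$. Put $p(x)=r(x,\infty)$.

Let $\mathcal Sf$ be the solution of
$$Dv=\sigma f,\qquad v(\infty)=0.$$
In the coordinate $w=1/z$ the equation reads $Dv=-\sigma(w)(w/\bar w)f$. Hence $\mathcal S:\mathcal C^{-\tau}\to\mathcal C^{1-\tau}$ is bounded. Its kernel is
$$s(x,y)=\frac1{2\pi(x-y)\sigma(y)},\qquad |s(x,y)|=\frac{p(x)}{2\pi r\,p(y)}.$$
Define the real-linear operator $K_aw=\mathcal S(\overline{aw})$.

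**Mollifiers.** Fix a smooth radial probability density $\eta$ supported in $B_{1/2}\subset\mathbb C$. The cutoff $\epsilon$ runs through $\frac18,\frac1{16},\dots$, and $L=\log(1/\epsilon)$. Let $\eta_\epsilon$ be the kernel $\epsilon^{-2}\eta(r/\epsilon)$, on the sphere or the plane, and also the operator it defines. Put
$$u_\epsilon=\eta_\epsilon u,\qquad \delta_\epsilon=\eta_\epsilon\eta_\epsilon,\qquad \chi(r)=\int_0^r2\pi t\,\delta_\epsilon(t)\,dt.$$
Then $\chi=1$ for $r\ge\epsilon$, and $\chi\le Cr^2/\epsilon^2$. The function $s(\cdot,y)$ is harmonic on $S^2\setminus\{y\}$. By the mean value property, the kernel of $\delta_\epsilon\mathcal S$ is
$$s_\epsilon(x,y)=\chi(r)\,s(x,y)+(1-\chi(r))\,s(-1/\bar x,y).\tag{3}$$

**The free field.** Let $\phi$ be the complex Gaussian free field on $S^2$ with zero average and formal density $\exp(-\frac12\int|\nabla\phi|^2)$. Then $D\phi$ is white noise on $\mathbb C$, and
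$$E\phi(x)\phi(y)=0,\qquad E\phi(x)\overline{\phi(y)}=G(r)=-\tfrac1\pi\log r+\text{const}.$$
The covariance $G_\epsilon$ of $\phi_\epsilon$ is $O(L)$ and solves $-\nabla^2G_\epsilon=2(\delta_\epsilon-1/4\pi)$. Hence
$$G_\epsilon'(r)=-\frac{\chi}{\pi r}+\frac{r(1-\chi)}{\pi(4-r^2)}.\tag{4}$$
For $r\ge\epsilon$, the difference $G_\epsilon-G$ is a constant of size $O(\epsilon)$.

Let $\mathbb M$ be the $\sigma$-finite law of $u=c+\phi$, where $c\in\mathbb C$ has Lebesgue measure.

Call $u$ *admissible* if $u_\epsilon^k$ converges locally in $\mathcal C^{-\tau}$ for each $k\le n$, and call the limit $u^k$. If $u$ is admissible and $v\in\mathcal C^{2\tau}$, then $u+v$ is admissible and the binomial formula holds.

Since $E\phi\phi=0$, the power $\phi_\epsilon^k$ is already a Wick power. The standard estimates for Wick powers [DPD] show that $\phi$ is almost surely admissible, that $\phi^k$ does not depend on the mollifier, and that
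$$\big\|\,\|\phi^k\|_{-\tau}\big\|_{L^q}\le Cq^{k/2},\qquad \big\|\,\|\phi^k_\epsilon-\phi^k\|_{-\tau}\big\|_{L^q}\le Cq^{k/2}\epsilon^\gamma.\tag{5}$$
Also $\|\phi_\epsilon\|_\infty=O(L)$ almost surely. The same statements hold locally for planar free fields.

**Negligible errors.** Call a family $E_\epsilon(u)$ *negligible* if
$$\|E_\epsilon(c+\phi)\|_{L^q(d\phi)}\le C\big(qR(1+|c|)\big)^N\epsilon^\gamma\qquad(q\ge2).$$
Then $E_\epsilon\to0$ almost everywhere. Apply Chebyshev's inequality with $q$ a small power of $1/\epsilon$. For a smaller $\gamma$ and all small $\epsilon$, this gives
$$P_\phi(|E_\epsilon|>1)\le\exp(-\epsilon^{-\gamma})\quad\text{if }R(1+|c|)\le\epsilon^{-\gamma}.\tag{6}$$
The Gaussian variable $\phi_\epsilon(x_0)$ has variance $O(L)$. So for fixed $R$ and $x_0$,
$$\mathbb M\big(|E_\epsilon|>1,\ |u_\epsilon(x_0)|\le L^2\big)\le C\exp(-\epsilon^{-\gamma/2}).\tag{7}$$

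## 3. The Witten equation with rough coefficients

**Lemma 1.** *If $a\in\mathcal C^{-\tau}(S^2)$, $w\in\mathcal C^{3/4}(S^2)$ and $w+K_aw=0$, then $w=0$.*

*Proof.* Near any point, including $\infty$, we have $Dw=Y\bar w$ with $Y\in\mathcal C^{-\tau}$. After magnifying a small disc and cutting off, we may assume that $Y$ is small and compactly supported. By contraction, the equation $DF=Y\bar F$ has solutions $F_1,F_2$ close to $1,i$ in $\mathcal C^{1-\tau}(\mathbb C)$.

Write $w=f_1F_1+f_2F_2$ with $f_1,f_2$ real, and put $f=f_1+if_2$. Leibniz' rule gives $F_1Df_1+F_2Df_2=0$. Equivalently,
$$Df=\nu\,D\bar f,\qquad \nu=-\frac{F_1+iF_2}{F_1-iF_2},$$
and $\nu$ is small in $\mathcal C^{1-\tau}$.

For a cutoff $\varphi$, the distribution $g=D(\varphi f)\in H^{-1/3}$ satisfies $g-\nu\overline{\mathcal Bg}\in L^2$, where $\mathcal B$ is the Beurling transform. The Neumann series converges in both $H^{-1/3}$ and $L^2$, so $f\in H^1_{\rm loc}$. Thus $f$ is quasiregular. By Stoïlow factorization [AIM], either $f\equiv0$ or its zeros are isolated and have positive index. The same holds for $w$.

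Since $S^2$ is connected, this alternative holds globally. The indices of the zeros of a function on $S^2$ sum to zero, and $w(\infty)=0$. Hence $w\equiv0$. ∎

The next lemma contains the two arguments we take from [FJR, §§3.2–3.3].

**Lemma 2.** *Let $\lambda\in\mathbb C\setminus\{0\}$. Let $v\in\mathcal C^{3/4}_{\rm loc}(\mathbb C)$ be bounded and solve $Dv+\lambda\omega\bar v^d=0$. Suppose that either $\omega=1$, or $\omega=z/\bar z$ and $v(0)=0$. Then $v=0$.*

*Proof.* If $\omega=1$, then $D(v^n)=-n\lambda|v|^{2d}$. Test with $\psi^\alpha$, where $\psi$ is a cutoff at scale $t$ and $\alpha=2d/(d-1)>2$. Young's inequality gives
$$\int\psi^\alpha|v|^{2d}\le C\int|D\psi|^\alpha=Ct^{2-\alpha}\to0\qquad(t\to\infty).$$

In the second case $D(v^n/z^2)=-n\lambda|v|^{2d}/|z|^2$ away from $0$. Integrate over $s<|z|<t$. The boundary terms are $O(s^{3n/4-1})+O(1/t)$, which tends to zero as $s\to0$ and $t\to\infty$. ∎

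**Lemma 3.** *Suppose $\|\lambda\|_{C^1(B_2)}+\|1/\lambda\|_\infty\le C_0$ and $Y_j\in\mathcal C^{-\tau}(B_2)$. Let $v\in\mathcal C^{1-\tau}_{\rm loc}(B_2)$ solve*
$$Dv+\lambda\omega\bar v^d=\sum_{j=0}^{d-1}Y_j\bar v^j,$$
*where either $\omega=1$, or $\omega=z/\bar z$ and $v(0)=0$. Put*
$$Y_*=1+\sum_j\|Y_j\|_{-\tau}^{1/(d-j-\tau(d-1))}.$$
*Then $\sup_{B_1}|v|\le CY_*$ and $\|v\|_{\mathcal C^{1-\tau}(B_{1/2})}\le CY_*^{5d}$, with $C=C(d,C_0)$.*

*Proof.* Let $\varphi$ be a cutoff supported in a unit ball on which $|v|\le M$. For $j<d$,
$$\|\varphi\bar v^j\|_{2\tau}\le C(1+M)^d(1+\|\varphi v\|_{2\tau}),\qquad \|\varphi v\|_{2\tau}\le CM^{1/2}\|\varphi v\|_{1-\tau}^{1/2}.$$
The Schauder estimate for $D(\varphi v)$ therefore gives
$$\|\varphi v\|_{1-\tau}\le C(1+M)^{2d+1}\Big(1+\sum_j\|Y_j\|_{-\tau}\Big)^2.\tag{8}$$
So the second bound follows from the first.

Suppose the first bound fails along a sequence. Let $x$ maximize $(\frac32-|x|)|v(x)|^{d-1}$ over $B_{3/2}$. Put $M=|v(x)|$, $t=\frac32-|x|$ and $\ell=M^{1-d}$. Then $M/Y_*\to\infty$ and $t/\ell\to\infty$, and $|v|\le2M$ on $B_{t/2}(x)$.

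The function $\tilde v=M^{-1}v(x+\ell\,\cdot)$ solves an equation of the same form. Its lower-order coefficients have norms at most
$$CM^{j-d+\tau(d-1)}\|Y_j\|_{-\tau}\to0.$$
By (8), a subsequence converges in $\mathcal C^{3/4}_{\rm loc}$ to a bounded function of modulus $1$ at the origin.

If $\omega=1$ or $|x|/\ell\to\infty$, the limit solves the first equation of Lemma 2. Otherwise a translate solves the second and vanishes at the singular point. Both cases contradict Lemma 2. ∎

## 4. The model on the sphere

### The determinant

Put $\mathcal K_a=\mathcal D^{-1}(aP_++\bar aP_-)$, acting on $H^{1/2}$ spinors. Let $K_a$ act on the real Hilbert space $H^{1/2}(S^2;\mathbb C)$. We use the regularized determinant
$$\det{}_3(1+K)=\prod_j(1+z_j)e^{-z_j+z_j^2/2},$$
where $z_j$ are the eigenvalues of $K$. It is continuous on $S_3$ and bounded on bounded sets [Si]. Define
$$\Delta(a)=\det{}_3(1+\mathcal K_a),\qquad Q(a)=\inf\{\|A\|_{S_2}^2+\|B\|_{S_3}^3:\ \mathcal K_a=A+B\}.$$

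**Lemma 4.** *The $S_3$ norms of $\mathcal K_a$ and $K_a$ are at most $C\|a\|_{-\tau}$. For $a$ in the $\mathcal C^{-\tau}$ closure of the smooth functions,*
$$0\le\Delta(a)=\det{}_3(1+K_a)\le e^{C_1Q(a)}.$$
*If $a$ is smooth, then $\Delta(a)>0$. The function $\Delta$ is invariant under $O(3)$ and under constant phase changes of $a$.*

*Proof.* Factor $\mathcal K_a$ as
$$H^{1/2}\hookrightarrow H^{2\tau}\to H^{-2\tau}\to H^{1-2\tau}\hookrightarrow H^{1/2}.\tag{9}$$
Both embeddings lie in $S_6$, so the product lies in $S_3$.

The same factorization applies to $K_a$ if the normalization $v(\infty)=0$ is replaced by $\int v=0$. The difference has real rank at most two. Its norm is at most $C\|a\|_{-\tau}$, because $H^{1/2}\subset W^{2\tau,3}$ and $W^{1-2\tau,3}\subset C^0$.

Let $a$ be smooth. For both operators, the traces of odd powers vanish, and the trace of the $2k$-th power ($k\ge2$) is
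$$2\,\mathrm{Re}\int\prod_{i\in\mathbb Z/k}\frac{(\sigma a)(x_i)\,\overline{(\sigma a)(y_i)}\;d^2x_i\,d^2y_i}{4\pi^2(x_i-y_i)(\bar y_i-\bar x_{i+1})}.\tag{10}$$
For $\mathcal K_a$ this follows from the conformal covariance of $\mathcal D$. For $K_a$, insert $\delta_\epsilon$ and use dominated convergence, with the bound $|s_\epsilon|\le C(1/r+1/p(y))$ from (3).

The two determinants therefore agree at $ta$ for small $t$, and hence for all real $t$ by analyticity. Rotation invariance is clear for $\mathcal K_a$. Formula (10) is invariant under constant phases. It is also invariant under reflection, which reverses the orientation of the loop.

For smooth $a$, elliptic regularity and Lemma 1 show that $1+tK_a$ is injective for all real $t$. So the real function $t\mapsto\Delta(ta)$ never vanishes, and $\Delta(a)>0$. The statements for general $a$ follow by continuity.

Finally, put $\psi(t)=t^3/(1+t)$, which is increasing and convex. We have $\log|(1+z)e^{-z+z^2/2}|\le C\psi(|z|)$. Weyl's inequality [Si] bounds $\log\Delta(a)$ by $C\sum_j\psi(s_j(\mathcal K_a))$, where $s_j$ are the singular values. The upper bound now follows from $s_{2j-1}(A+B)\le s_j(A)+s_j(B)$. ∎

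### The action

Put $b=RW'(u)$ and $a=RW''(u)$. Their cutoff versions are $b_\epsilon=RW'(u_\epsilon)$ and $a_\epsilon=RW''(u_\epsilon)$. The potential in (1) and the second-order term omitted from $\det_3$ both diverge. We regularize them together:
$$U_\epsilon=\frac12\iint\delta_\epsilon(r)\,b_\epsilon(x)\overline{b_\epsilon(y)}-\iint\frac{\chi(r)^2}{4\pi^2r^2}\,a_\epsilon(x)\overline{a_\epsilon(y)}.\tag{11}$$

**Lemma 5.** *There is an $O(3)$-invariant function $U$ such that $U_\epsilon-U$ is negligible. There are also functions $U_\epsilon^\circ$, with $U_\epsilon^\circ-U$ negligible, such that*
$$U^\circ_\epsilon\ge R^2\int\Big(\tfrac12|W'(u_\epsilon)|^2-CL^N(1+|u_\epsilon|)^{2d-2}\Big).\tag{12}$$

*Proof.* Put $f_k=W^{(k+1)}(u_\epsilon)$, and let colons denote Wick ordering at fixed $c$. Wick's theorem gives
$$f_j(x)\overline{f_j(y)}=\sum_i\frac{G_\epsilon(r)^i}{i!}:\!f_{j+i}(x)\overline{f_{j+i}(y)}\!:.$$
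Let $\Phi_{k,\epsilon}(r)$ be $4\pi$ times the average of $:\!f_k(x)\overline{f_k(y)}\!:$ over pairs at distance $r$. Then
$$U_\epsilon=\frac{R^2}2\sum_{k=0}^d\int_0^2\beta_{k,\epsilon}\Phi_{k,\epsilon}\,dr,\qquad \beta_{k,\epsilon}=\chi'\frac{G_\epsilon^k}{k!}-\frac{\chi^2}{\pi r}\frac{G_\epsilon^{k-1}}{(k-1)!},$$
where the last term is absent for $k=0$. By (4),
$$\beta_{k,\epsilon}=\big(\chi G_\epsilon^k/k!\big)'+O(\epsilon L^N)1_{r<\epsilon}.$$
Hence $\int\beta_{k,\epsilon}=G(2)^k/k!+O(\epsilon L^N)$, while $\int|\beta_{k,\epsilon}|\le CL^N$. This is the cancellation of the two divergences.

The covariance of $:\!\phi^i_\epsilon(x)\bar\phi^j_\epsilon(y)\!:$ and $:\!\phi^i_{\epsilon'}(x')\bar\phi^j_{\epsilon'}(y')\!:$ is
$$i!\,j!\,G_{\epsilon\epsilon'}(x,x')^i\,G_{\epsilon\epsilon'}(y,y')^j,\qquad G_{\epsilon\epsilon'}=\eta_\epsilon\eta_{\epsilon'}G.$$
The logarithmic kernel $G$ varies Hölder continuously in every $L^q$, $q<\infty$, under rotation and mollification. Write the average over pairs as an average over $SO(3)$. Hölder's inequality and hypercontractivity then give
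$$\|\Phi_{k,\epsilon}(r)-\Phi_{k,\epsilon'}(r')\|_{L^q(d\phi)}\le C(q(1+|c|))^N(\epsilon+\epsilon'+|r-r'|)^\gamma.$$
So $\Phi_{k,\epsilon}$ has a Hölder continuous limit $\Phi_k$. Subtracting the value at $r=0$ shows that $U_\epsilon-U$ is negligible, where
$$U=\frac{R^2}2\sum_k\frac1{k!}\Big[G(2)^k\Phi_k(0)+\int_0^2(G^k)'\,\big(\Phi_k(r)-\Phi_k(0)\big)\,dr\Big].$$

Define $U_\epsilon^\circ$ by replacing the $k=0$ term of $U_\epsilon$ with $\frac{R^2}2\Phi_{0,\epsilon}(0)$. This change is negligible. Now undo the Wick ordering. Every term other than $\frac{R^2}2\int|f_0|^2$ involves only the $f_k$ with $k\ge1$, which have degree at most $d-1$. This gives (12). ∎

Define
$$\rho=e^{-U}\Delta(a)\ge0,\qquad Z_R=\int\rho\,d\mathbb M,\qquad \mu_R=Z_R^{-1}\rho\,\mathbb M.$$
Lemma 6 shows that $Z_R<\infty$. Proposition 9 shows that $Z_R>0$ for large $R$.

**Lemma 6.** *The majorant $\rho^*=\exp(-U+4C_1Q(a))\ge\rho$ satisfies*
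$$\int(\rho^*)^2e^{|c|^2}d\mathbb M\le e^{CR^3}.$$
*In particular $\rho^*\in L^1(\mathbb M)$.*

*Proof.* Let $\Pi$ be the projection onto $|\mathcal D|\le1/\epsilon$, and put $A=\Pi\mathcal K_{a_\epsilon}\Pi$. Cauchy–Schwarz for traces and the homogeneity of $S^2$ give
$$\|A\|_{S_2}^2\le\operatorname{tr}\big(\Pi|\mathcal D|^{-2}|a_\epsilon|^2\big)\le CL\int|a_\epsilon|^2.$$
On the range of $1-\Pi$, the embeddings in (9) have $S_6$ norm $O(\epsilon^\gamma)$. Together with (5), this shows that $\|\mathcal K_a-A\|_{S_3}$ is negligible.

By (12), Young's inequality and $\int|u_\epsilon|^2\ge|c|^2$, we obtain for every $\epsilon$
$$\log\rho^*\le-|c|^2+CR^2L^N+E_\epsilon,$$
with $E_\epsilon$ negligible.

Let $\epsilon_0$ be the largest cutoff to which (6) applies. Then $L_0=\log(1/\epsilon_0)\le C\log(R(2+|c|))$. Decompose according to the largest $\epsilon\le\epsilon_0$ with $E_\epsilon\le1$. This gives
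$$E_\phi(\rho^*)^2\le e^{-2|c|^2}\Big(e^{CR^2L_0^N}+\sum_{\epsilon\le\epsilon_0}e^{CR^2L^N-\epsilon^{-\gamma}}\Big)\le e^{-2|c|^2+CR^2\log^N(R(2+|c|))}.$$
Multiply by $e^{|c|^2}$ and integrate over $c$. ∎

By (7), we have the following **domination principle**. Fix $R$, and let $0\le F_\epsilon\le e^{CL^N}$ be supported in $\{|u_\epsilon(x_0)|\le L^2\}$. Suppose that $F_\epsilon\le C\rho^*$ wherever some negligible family has modulus at most $1$. Then $(F_\epsilon-C\rho^*)_+\to0$ in $L^1(\mathbb M)$. So dominated convergence and the reverse Fatou lemma apply to $F_\epsilon$.

### Reflection positivity

Let $\theta z=-\bar z$ and $\theta u=u\circ\theta$.

**Proposition 7.** *If $F$ is a bounded function of the restriction of $u$ to $\{\operatorname{Re}z>0\}$, then $\int\overline{F(\theta u)}F(u)\,\rho\,d\mathbb M\ge0$.*

*Proof.* Let $0\le g\le1$ be smooth and $\theta$-invariant, equal to $0$ within distance $2\epsilon$ of the fixed circle of $\theta$, and equal to $1$ beyond distance $4\epsilon$. Let $U^g_\epsilon$ be (11) with $ga_\epsilon,gb_\epsilon$ in place of $a_\epsilon,b_\epsilon$. Put
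$$\rho_\epsilon=1\{|u_\epsilon|\le L^2\text{ on }\operatorname{supp}g\}\;e^{-U_\epsilon^g}\,\Delta(ga_\epsilon).$$

The set $\{g\ne1\}$ has area $O(\epsilon)$. The kernels in (11) have integral $O(L)$ in each variable, and $L^{2/\tau}\subset\mathcal C^{-\tau}$. So $U^g_\epsilon-U$ and $\|ga_\epsilon-a\|_{-\tau}$ are negligible. Moreover $Q(ga_\epsilon)\le4Q(a)+C\|ga_\epsilon-a\|_{-\tau}^3$. The domination principle gives $\rho_\epsilon\to\rho$ in $L^1(\mathbb M)$. It therefore suffices to treat $\rho_\epsilon$.

Choose a smooth domain $\Omega\Subset\{\operatorname{Re}z>0\}\subset\mathbb C$ with $\operatorname{supp}g\subset\Omega\cup\theta\Omega$. Write $ga_\epsilon=a_1+\theta a_2$, with $a_1,a_2$ supported in $\Omega$. On the real Hilbert space $L^2(\Omega\cup\theta\Omega,d^2z;\mathbb C)$, let $S$ have kernel $1/(2\pi(x-y))$, and let $V_iw=\sigma\overline{a_iw}$. Then $V_i^*=V_i$ and $\theta S\theta=S^*$.

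Put $K_+=SV_1$ and $K_-=S\theta V_2\theta$. By (10), $\Delta(ga_\epsilon)=\det_3(1+K_++K_-)$. By Lemma 4, the operators $M_i=V_i(1+SV_i)^{-1}$ exist.

The compressions of $S\theta$ and $-\theta S$ to $L^2(\Omega)$ are positive trace-class operators $P$ and $\bar P$. Indeed, their kernels are the Szegő kernel $1/(2\pi(x+\bar y))$ and its conjugate. We have
$$(1+K_+)^{-1}(1+K_++K_-)(1+K_-)^{-1}=1-SM_1S\theta M_2^*\theta.$$
Take determinants, first with finite-rank approximations of the $V_i$. This gives
$$\Delta(ga_\epsilon)=\Delta(a_1)\Delta(a_2)\,e^{\operatorname{tr}K_+K_-}\det(1+A_1A_2^*),\qquad A_i=\bar P^{1/2}M_iP^{1/2}.$$

The number
$$\operatorname{tr}K_+K_-=-2\operatorname{Re}\iint\frac{a_1(x)\overline{\theta a_2(y)}}{4\pi^2r^2}$$
is exactly the part of $U_\epsilon^g$ that couples the two hemispheres. It therefore cancels in $\rho_\epsilon$. Also
$$\det(1+A_1A_2^*)=\sum_k\langle\wedge^kA_1,\wedge^kA_2\rangle_{S_2}.$$
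Thus $\rho_\epsilon(u)=\langle\Gamma(u),\Gamma(\theta u)\rangle$, where $\Gamma$ takes values in a Hilbert space and depends only on the right hemisphere.

Under $\mathbb M$, the field is the sum of a $\theta$-invariant harmonic extension and two independent Dirichlet free fields. So $\mathbb M$ is reflection positive. Apply this to $F\,\Gamma\,1\{\|\Gamma\|\le M\}\in L^2(\mathbb M)$ and let $M\to\infty$. ∎

## 5. Counting solutions of the Witten equation

For admissible $u$, put
$$h(u)=\mathcal S\bar b,\qquad Tu=u+h(u),\qquad X=-R\operatorname{Re}\int z\,W(u)\,dA.$$
Then $D(Tu)=Du+R\sigma\overline{W'(u)}$ is the Witten operator on the sphere, with marked point $\infty$.

The regularized maps are $h_\epsilon(u)=\eta_\epsilon\mathcal S\bar b_\epsilon$ and $T_\epsilon u=u+h_\epsilon(u)$. The map $h_\epsilon$ is $C^1$ from $H^{-1}$ to every $H^s$. So the Gaussian change-of-variables formula and Sard's lemma [UZ, Chapters 3–4] apply. For $F\ge0$ they give
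$$\int_AF(T_\epsilon u)\,\Lambda_\epsilon\,d\mathbb M=\int F(y)\,\#(A\cap T_\epsilon^{-1}y)\,d\mathbb M(y),\tag{13}$$
where
$$\Lambda_\epsilon=|\det(1+h_\epsilon')|\exp\big(-\langle\nabla u,\nabla h_\epsilon\rangle-\tfrac12\|\nabla h_\epsilon\|_{L^2}^2\big).$$
To obtain this version for $\mathbb M$, apply the Gaussian formula to $e^{-|c|^2}\mathbb M$ and absorb the weight into $F$.

**Lemma 8.** *There is a negligible family $E_\epsilon$ such that*
$$\Lambda_\epsilon=|\det{}_3(1+\delta_\epsilon K_{a_\epsilon})|\,e^{X(u_\epsilon)-U+E_\epsilon}.$$
*In particular $\Lambda_\epsilon\to e^X\rho$ almost everywhere.*

*Proof.* Since $D\sigma=-z\sigma^2$,
$$-\langle\nabla u,\nabla h_\epsilon\rangle=-R\operatorname{Re}\int\sigma\,D(W(u_\epsilon))\,d^2z=X(u_\epsilon).$$

Next, $h_\epsilon'=\eta_\epsilon K_{a_\epsilon}\eta_\epsilon$ is antilinear, so its real trace is zero. Hence
$$\det(1+h_\epsilon')=\det{}_3(1+\delta_\epsilon K_{a_\epsilon})\exp\Big(-\operatorname{Re}\iint s_\epsilon(x,y)\overline{s_\epsilon(y,x)}\,a_\epsilon(x)\overline{a_\epsilon(y)}\Big).$$
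By (3),
$$s_\epsilon(x,y)\overline{s_\epsilon(y,x)}=-\frac{\chi^2}{4\pi^2r^2}+1_{r<\epsilon}\,O\Big(\frac1{\epsilon p(x)}+\frac1{\epsilon p(y)}+\frac1{p(x)p(y)}\Big).$$

Finally, $\|\nabla h_\epsilon\|_{L^2}^2=\operatorname{Re}\iint k_\epsilon(x,y)\,b_\epsilon(x)\overline{b_\epsilon(y)}$. Differentiating (3) gives
$$k_\epsilon=\sigma(x)^{-1}D_xs_\epsilon=\frac{1+x\bar y}{1+\bar xy}\Big(\delta_\epsilon(r)-\frac{1-\chi}{\pi(4-r^2)}\Big).$$
The prefactor has modulus one and equals $1+O(\epsilon|y|)$ for $r\le\epsilon$.

Both kernels thus differ from the corresponding ones in (11) by $O(\epsilon)$ in $L^1(S^2\times S^2)$. Pointwise moments of $u_\epsilon$ grow only as powers of $L$, so the resulting errors are negligible. The last claim follows because $\delta_\epsilon K_{a_\epsilon}\to K_a$ in $S_3$. ∎

Existence of solutions gives a lower bound on the partition function.

**Proposition 9.** *For large $R$, $\log Z_R\ge-CR^{5/4}$.*

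*Proof.* Let $\mathcal Y$ be the set of admissible $y$ with $\|y_\epsilon\|_\infty=O(L)$ and $\|y^k\|_{-\tau}\le M_0$ for $k\le n$. Fix $M_0$ so that $\mathbb M(\mathcal Y)\ge1$. For $y\in\mathcal Y$, consider the equation
$$v+h(y+v)=0,\qquad v\in\mathcal C^{2\tau}(S^2).\tag{14}$$
Any solution lies in $\mathcal C^{1-\tau}$, vanishes at $\infty$, and satisfies
$$Dv+R\sigma\sum_{j=0}^d\frac1{j!}\overline{W^{(j+1)}(y)}\,\bar v^j=0.$$

Magnify the charts $z$ and $1/z$ by a factor comparable to $R$. Lemma 3 then applies, with its second alternative at $\infty$ and its first elsewhere. The coefficients satisfy $\|Y_j\|_{-\tau}\le CR^\tau$, so $Y_*\le CR^{2\tau}$. Scaling back,
$$\|v\|_{2\tau}<CR^{11d\tau}.\tag{15}$$

We compute the Leray–Schauder degree of (14) on the ball (15). First multiply the terms with $j<d$ by a parameter decreasing from $1$ to $0$. The bound (15) persists. Then decrease the leading coefficient to $0$. By Lemma 1, $v=0$ is the only solution during this second homotopy. So the degree is $1$.

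The compact maps $h_\epsilon(y+\cdot)$ converge to $h(y+\cdot)$ uniformly on this ball. For small $\epsilon$ there is therefore a $v$ in the ball with $T_\epsilon(y+v)=y$. Since $11dn\tau<1/4$, for large $R$ and small $\epsilon$ the point $y+v$ belongs to
$$A_\epsilon=\{u:\ \|u_\epsilon\|_\infty\le L^2,\ \ \|u_\epsilon^k\|_{-\tau}\le R^{1/4}\text{ for }1\le k\le n\}.$$
By (13) and Fatou's lemma, $\liminf\int_{A_\epsilon}\Lambda_\epsilon\,d\mathbb M\ge1$.

On $A_\epsilon$ we have $|X(u_\epsilon)|\le CR^{5/4}$. For fixed $R$, the factor $\det_3$ in Lemma 8 is bounded on $A_\epsilon$. The kernel formulas in the proof of that lemma give $\Lambda_\epsilon\le e^{CL^N}$ there. The domination principle now yields
$$1\le\int\limsup_\epsilon 1_{A_\epsilon}\Lambda_\epsilon\,d\mathbb M\le e^{CR^{5/4}}Z_R.\qquad∎$$

Uniqueness of solutions gives an inequality in the other direction.

**Proposition 10.** *For continuous $F\ge0$ on $H^{-1}(S^2)$,*
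$$\int F(Tu)\,e^X\rho\,d\mathbb M\le\int F\,d\mathbb M.$$

*Proof.* Fix $M$, and put $B_\epsilon=\{u:\|h_\epsilon(u)\|_{3/4}\le M\}$. Let $I_\epsilon$ be the set of $u\in B_\epsilon$ whose $T_\epsilon$-image is shared by no other point of $B_\epsilon$. By (13),
$$\int_{I_\epsilon}F(T_\epsilon u)\Lambda_\epsilon\,d\mathbb M\le\int F\,d\mathbb M.$$

We claim that an admissible $u$ with $\|h(u)\|_{3/4}<M$ lies in $I_\epsilon$ for all small $\epsilon$. Otherwise, along a subsequence, there are $w\ne0$ with $\|w\|_{3/4}\le2M$ and
$$w+\eta_\epsilon K_{q_\epsilon}\eta_\epsilon w=0,\qquad q_\epsilon=R\int_0^1W''(u_\epsilon+t\,\eta_\epsilon w)\,dt.$$
Along a further subsequence, $q_\epsilon\to q$ in $\mathcal C^{-\tau}$. The functions $w/\|w\|_{3/4}$ are bounded in $\mathcal C^{1-\tau}$ by the equation. So they subconverge in $\mathcal C^{3/4}$ to a nonzero element of $\ker(1+K_q)$. This contradicts Lemma 1.

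Now apply Fatou's lemma and Lemma 8, and let $M\to\infty$. ∎

**Proposition 11.** *Under $\mu_R$, the law of $Du+R\sigma\overline{W'(u)}$ has relative entropy at most $CR^{5/4}$ with respect to white noise on $\mathbb C$.*

*Proof.* Let $c'$ be the average of $Tu$ over $S^2$. Then $|c'|\le|c|+CR\|W'(u)\|_{-\tau}$. By Cauchy–Schwarz, (5), Lemma 6 and Proposition 9,
$$\mu_R(|c'|>Rt)\le\exp\big(CR^3-\tfrac12t^{1/n}\big).$$
Hence $E_{\mu_R}\log(1+|c'|^2)\le C\log R$.

The same argument shows that $X$ is integrable. The rotation $z\mapsto-z$ preserves $\mu_R$ and changes the sign of $X$. So $E_{\mu_R}X=0$.

Let $H$ be a bounded continuous function of the field modulo constants. Apply Proposition 10 to
$$F(c+\phi)=\pi^{-1}(1+|c|^2)^{-2}e^{H(\phi)}.$$
Jensen's inequality gives
$$E_{\mu_R}H(Tu)-\log Ee^{H(\phi)}\le-\log Z_R+C\log R\le CR^{5/4}.$$
The supremum of the left side over $H$ is the entropy of $Tu$ modulo constants, relative to $\phi$. Applying $D$ cannot increase relative entropy. ∎

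## 6. The infinite-volume limit

### Tightness and the Witten equation

The stereographic image of $\mu_R$ is the law of $x\mapsto u(x/2R)$.

The unit disc contains of the order of $R^{3/2}$ disjoint discs of radius $R^{-3/4}$. Entropy relative to a product measure is superadditive. So on one of these discs, with center $z_R$, the field of Proposition 11 has entropy $O(R^{-1/4})$. By Pinsker's inequality, its law there approaches white noise in total variation.

Put
$$O_R(z)=\frac{z+z_R}{1-\bar z_Rz},\qquad \psi_R(x)=O_R(x/2R),\qquad u_R=u\circ\psi_R.$$
Since $O_R$ is a rotation of $S^2$, the field $u_R$ has the same law as $u(\cdot/2R)$.

The transformation $\xi\mapsto\overline{\psi_R'}\,\xi\circ\psi_R$ preserves white noise. We can therefore couple $u_R$ with a planar white noise $\xi$ so that, with probability tending to $1$,
$$Du_R+\lambda_R\overline{W'(u_R)}=\xi\quad\text{on }B_{R^{1/5}}.$$
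Here $\lambda_R=R\,\overline{\psi_R'}\,\sigma\circ\psi_R$, which tends to $1$ in $C^\infty_{\rm loc}$.

Let $Z$ be the planar free field with $DZ=\xi$ and $Z(\eta)=0$. On the coupling event, $v_R=u_R-Z$ lies locally in $\mathcal C^{1-\tau}$ and solves
$$Dv_R+\lambda_R\overline{W'(Z+v_R)}=0.$$
This uses the fact that the powers of $Z$ do not depend on the mollifier. On every fixed ball, Lemma 3 bounds $\|v_R\|_{1-\tau}$ by a finite function of $Z$ alone.

So along every sequence $R\to\infty$ the laws of $u_R$ are tight. Take a joint limit in law with $(Z,\dots,Z^n)$. Every limit has the form $u=Z+v$, with $v\in\mathcal C^{3/4}_{\rm loc}$ and $Dv+\overline{W'(Z+v)}=0$. Thus $u$ is admissible and $\xi_1=DZ$ is white noise. This proves (a), and (2) for $\zeta=1$.

### Symmetry and moments

Rotations about $0$, the reflection $\theta$, and reflection positivity pass directly to the limit. For $t\in\mathbb C$, the map
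$$x\mapsto\frac{x+t}{1-\bar tx/4R^2}$$
represents a rotation of the sphere, and it converges to $x+t$ in $C^\infty_{\rm loc}$. So $\mu$ is translation invariant. Rotating the identity for $\xi_1$ gives (2) for all $|\zeta|=1$.

Consider any law under which $u$ is admissible and $\xi_1$ is white noise. Put $Z=D^{-1}(1_{B_3(x)}\xi_1)$ and apply Lemma 3 to $u-Z$ on $B_2(x)$. The coefficient $Y_j$ has degree $d-j$ in $\bar Z$. Hence (5) gives $\|Y_*\|_{L^q}\le Cq^{2/3}$, uniformly in $x$.

A partition of unity now gives $\|u(f)\|_{L^q}\le Cq^{2/3}\|f\|$. By Hölder's inequality, the $k$-point Schwinger functions are bounded by $C^k(k!)^{2/3}\prod\|f_i\|$. This is the growth condition required in [OS]. The second bound of Lemma 3 shows that $u_\epsilon^k(f)\to u^k(f)$ in every $L^q$ with $q<\infty$, for $k\le n$.

### Pure phases

The following argument is standard; compare [GJ]. Let $\mathcal I$ be the $\sigma$-algebra of translation-invariant events. Approximating by local functions and translating shows that every function in $L^2(\mathcal I)$ is measurable with respect to the right half-plane.

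Thus $\theta$ acts on $L^2(\mathcal I)$ as a positive unitary involution, that is, as the identity. The same holds for all reflections, and hence for all Euclidean motions. So almost every ergodic component is Euclidean invariant.

Applying reflection positivity to $1_AF$, with $A\in\mathcal I$, shows that almost every component is reflection positive. White noise is ergodic, so (2) passes to almost every component. The moment bounds then follow as above.

Fix such a component, and consider the joint spectral measure of the translations on $L^2$. The spectral projections of the punctured lines through $0$ are mutually orthogonal. They are unitarily equivalent by rotation invariance. Since $L^2$ is separable, they all vanish.

Hence time translations alone are ergodic. The Osterwalder–Schrader Hamiltonian $H$ therefore has a unique ground state $\Omega$, and $e^{-tH}$ converges strongly to the projection onto $\Omega$. This is clustering, and (b) is proved.

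### The field is not Gaussian

By (2), $\overline{W'(u)}=\frac12(\xi_1-\xi_{-1})$. So $W'(u)(f)$ has sub-Gaussian tails.

Suppose $u$ were Gaussian, and let $\nu$ be the spectral measure of $u-Eu$. By (2), $u$ is not deterministic, so $\nu\ne0$. The variable $W'(u)(f)$ would lie in the Wiener chaoses of order at most $d$. By Fatou's lemma, its top component would have variance at least a positive multiple of $\int|\hat f|^2d\nu^{*d}$. This is positive for a suitable $f$.

A Gaussian polynomial of exact degree $d\ge2$ does not have sub-Gaussian tails [Ja, Chapter 6]. This contradiction completes the proof of (c).

## 7. The vacuum and the mass gap

Fix a pure phase and put $\kappa=Eu$. All joint moments and cumulants of $\xi_\zeta(f_0),\dots,\xi_\zeta(f_k)$, taken without complex conjugates, vanish for $|\zeta|=1$. They are polynomials in $\zeta$, so each coefficient vanishes.

### The coefficient of $\zeta^0$

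This coefficient gives $E\,(Du(f))^k=0$ for $k\ge1$. By the mean value property, $\eta_\epsilon-\eta_t=Df$ for some $f\in C_c^\infty$. Hence $E\,(u(\eta_\epsilon)-u(\eta_t))^k=0$.

As $t\to\infty$, $u(\eta_t)\to\kappa$ in $L^2$ by ergodicity. The moment bounds extend this convergence to every $L^q$ with $q<\infty$. Therefore
$$E\,P(u_\epsilon(0))=P(\kappa)\quad\text{for every polynomial }P.\tag{16}$$
Since $EW'(u)=0$ by (2), we obtain $W'(\kappa)=0$. These are the chiral ring relations predicted in [LVW].

### The coefficient of $\zeta^1$

Let $m=\inf\operatorname{spec}(H|_{\Omega^\perp})$, and suppose $m>0$. If $F_1,F_2$ are localized on opposite sides of a strip of width $t$, then
$$|\operatorname{Cov}(F_1,F_2)|\le e^{-mt}\|F_1\|_{L^2}\|F_2\|_{L^2}.$$
Any $k$ points can be split into two groups by a strip of width at least $\mathrm{diam}/k$. So joint cumulants $\langle\,\cdot\,;\dots;\cdot\,\rangle$ of translated local fields decay exponentially in the diameter.

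Put $\Xi=\eta*\overline{W'(u)}$. For local $F$, define
$$\ell(F)=\int\langle\Xi(x);F\rangle\,d^2x.$$
This functional is translation invariant. It is $L^2$-continuous on variables localized in a fixed ball. Also put
$$\Gamma_k(y_1,\dots,y_k)=\int\langle\Xi(x);u_\epsilon(y_1);\dots;u_\epsilon(y_k)\rangle\,d^2x.$$

Take $f_0=\eta(\cdot-x)$ and $f_i=\eta_\epsilon(\cdot-y_i)$. Integrate the $\zeta^1$ coefficient of the joint cumulant over $x$. The terms containing $Du(f_0)$ are total derivatives and drop out. What remains is
$$D_{y_1}\cdots D_{y_k}\Gamma_k=0.$$
The function $\Gamma_k$ is integrable modulo translations. Its Fourier transform is continuous on $\{\sum p_i=0\}\subset\mathbb C^k$ and is annihilated by $\prod p_i$. Hence $\Gamma_k=0$ for $k\ge2$.

The moment–cumulant formula and (16) now give
$$\ell\big(W'(u_\epsilon(0))\big)=\sum_{k\ge1}\frac{\Gamma_k(0,\dots,0)}{k!}\,EW^{(k+1)}(u_\epsilon(0))=W''(\kappa)\,\ell(u_\epsilon(0)).$$
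Smear with $\eta$ and let $\epsilon\to0$:
$$\ell\big(\overline{\Xi(0)}\big)=W''(\kappa)\,\ell(u(\eta)).\tag{17}$$

Let $C_u$ and $C_W$ be the spectral densities of $u-\kappa$ and $\overline{W'(u)}$. They are continuous because of the gap. Adding the covariances of $\xi_1$ and $\xi_{-1}$ gives the sum rule
$$|p|^2C_u(p)+C_W(p)=2.\tag{18}$$
So the left side of (17) equals $C_W(0)=2$. Cauchy–Schwarz gives $|\ell(u(\eta))|^2\le C_W(0)\,C_u(0)$. Thus
$$2\le|W''(\kappa)|^2\,C_u(0).\tag{19}$$

It remains to bound $C_u(0)$. By (18), the field can be smeared at a sharp time with a spatial test function $\varphi$, normalized by $\|\varphi\|_{L^2}=1$. Its covariance in time has the form
$$k(t)=\int_{[m,\infty)}e^{-s|t|}\,d\nu(s),\qquad\text{so}\qquad \hat k(p_1)=\int\frac{2s}{p_1^2+s^2}\,d\nu(s).$$
By (18), $p_1^2\hat k(p_1)\le2$. Hence $\int2s\,d\nu\le2$, and so $\hat k(0)\le2/m^2$. Concentrating $\hat\varphi$ at $0$ gives $C_u(0)\le2/m^2$. With (19), this gives $m\le|W''(\kappa)|$, which proves (d). ∎

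### Proof of the Corollary

If $W=\lambda u^n$, then $\kappa=0$ and $W''(\kappa)=0$. So $m=0$.

If $W'=\lambda(u^d-1)$, multiply $u$ by a $d$-th root of unity. This preserves $\mathbb M$ and $b$, and multiplies $a$ by a constant phase. So it preserves $\mu_R$ and $\mu$. Each pure phase has $\kappa^d=1$, so all $d$ roots occur, with equal weight. ∎
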